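\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,hyperref}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\FF{\mathbb F}
\newcommand\EE{\mathbb E}
\newcommand\cO{\mathcal O}
\newcommand\cK{\mathcal K}
\newcommand\cG{\mathcal G}
\newcommand\fk{\mathfrak k}
\newcommand\fa{\mathfrak a}
\newcommand\fq{\mathfrak q}
\newcommand\bt{\mathbf t}
\newcommand\pt{\mathrm{pt}}
\newcommand\vir{\mathrm{vir}}
\newcommand\ev{\operatorname{ev}}
\newcommand\rk{\operatorname{rk}}
\newcommand\ord{\operatorname{ord}}
\newcommand\vol{\operatorname{vol}}
\newcommand\qvol{\operatorname{qvol}}
\newcommand\wtil{\widetilde}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
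\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\title[Quantum volumes of blow-ups]{A blow-up formula for quantum volumes and the symplectic invariance of the canonical volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ which is not uniruled. We study the local factor of its big quantum cohomology that contains the point class.

We show that the integral of the $n$-th power of the Euler class over this factor has a finite large radius limit. The limit is a rational number, it is a symplectic deformation invariant, and it is unchanged by blowing up any smooth center. The proof uses the difference equation of quantum $K$-theory at roots of unity of large prime order.

When $X$ has a minimal model with local complete intersection singularities, we show that this number computes the canonical volume of $X$. Among such varieties, in every dimension, the canonical volume and the property of being of general type are therefore symplectic deformation invariants.
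\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the original reasons to study Gromov--Witten (GW) invariants of blow-ups was to learn which birational invariants are symplectic \cite{Rua99b, Hu00, HLR08}. A basic test case is the canonical volume
\[
\vol(K_X)=\limsup_{m\to\infty}\ \frac{n!\,h^0(X,mK_X)}{m^n}
\]
of a smooth projective variety $X$ of dimension $n$. It is positive exactly when $X$ is of general type. If $V$ is a minimal model of $X$, that is, a birational projective variety with terminal singularities and nef canonical class, then $\vol(K_X)=K_V^n$. The number $K_X^n$ is a symplectic invariant, but it changes under blow-ups. The number $K_V^n$ is a birational invariant, but it is computed on a singular variety which the symplectic manifold $X$ does not obviously determine.

The difference between the two numbers is caused by rational curves, so quantum cohomology should correct it. Suppose that $X$ is the blow-up of a minimal surface $V$ at a point, and keep only the curves in the exceptional divisor $E$. Then $E*E=-\pt+QE$. The class $e=1-Q^{-1}E+Q^{-2}\pt$ is an idempotent, and $\int_X e*K_X*K_X=K_V^2$.

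In general, let $-\kappa$ be the Euler class of the big quantum cohomology of a non-uniruled $X$. Thus $\kappa$ is $K_X$ plus terms of higher degree. Let $e$ be the unit of the local factor that contains the point class. The example suggests the formula
\begin{equation}\label{eq:main}
\vol(K_X)=\lim_{Q\to0}\int_X e*\kappa^{*n}.
\end{equation}
Since $e$ has poles in the Novikov variables $Q$, even the existence of this limit needs a proof.

\subsection{Previous results}
For surfaces, the Kodaira dimension and the plurigenera are invariants of the smooth structure \cite{FQ95, FM97}. In higher dimensions this is false \cite{CL97}, and the symplectic structure is the natural substitute. Koll\'ar \cite{Kol98} and Ruan \cite{Rua99a} proved that uniruledness is a symplectic deformation invariant. Wu \cite{Wu26} has recently obtained partial results on the Kodaira dimension of threefolds.

Blow-up formulas for individual GW invariants go back to Hu \cite{Hu00} and Gathmann \cite{Gat01}. Lee and Yun \cite{LY26} proved such formulas for virtual cycles when the center is positive, and gave examples in which they fail otherwise. A comparison of two birational models involves centers of arbitrary sign. For these we use Iritani's decomposition theorem \cite{Iri23}, which holds for every center after a change of the big quantum parameter. It has been applied to rationality problems in \cite{KKPY25, Cai26}. For toric varieties, Gonz\'alez and Woodward \cite{GW19} matched factors of quantum cohomology with steps of the minimal model program. Blow-up formulas relate smooth varieties to each other, so they do not reach a singular minimal model by themselves.

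Our method belongs to the circle of ideas around Katz's theorem on $p$-curvature \cite{Kat70}. For monotone symplectic manifolds, Chen \cite{Che24} and Pomerleano and Seidel \cite{PS26} studied the singularities of the quantum connection through quantum Steenrod operations. Bai and Lee \cite{BL25} introduced a $K$-theoretic version of these operations for quasimaps. We extract similar operations for an arbitrary target from the adelic characterization of Givental and Tonita \cite{GT14, Giv20}. The difference operators are those of \cite{GT14, IMT15}.

\subsection{Summary of results}
Let $X$ be a smooth complex projective variety of dimension $n\ge2$ which is not uniruled. We prove the following.
\begin{enumerate}
\item The limit in \eqref{eq:main} exists along every generic direction of the K\"ahler cone. It is a rational number $\qvol(X)$, independent of the direction and of the big quantum parameter, and it is a symplectic deformation invariant.
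\item If $\wtil X$ is the blow-up of $X$ along any smooth center, then
\[
\qvol(\wtil X)=\qvol(X).
\]
\item If $X$ has a minimal model with local complete intersection (lci) singularities, then
\[
\qvol(X)=\vol(K_X).
\]
\end{enumerate}
These are Theorems~\ref{thm:sympl}, \ref{thm:blowup} and \ref{thm:volume}. Together they give our main application, Corollary~\ref{cor:main}.

\begin{thm*}
Let $X$ and $X'$ be symplectically deformation equivalent smooth projective varieties, each having a minimal model with lci singularities. Then $\vol(K_X)=\vol(K_{X'})$. In particular, $X$ is of general type if and only if $X'$ is.
\end{thm*}

There is no restriction on the dimension, on the dimension of the singular locus, or on the birational map to the minimal model.

\begin{rmk}
We expect \eqref{eq:main} to hold for all terminal minimal models, but we do not prove this. The lci hypothesis is used only in Proposition~\ref{prop:lci}. We also do not distinguish between the Kodaira dimensions $0,\dots,n-1$.
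\end{rmk}

\smallskip
\noindent\textit{Idea of the proof.}
At a $p$-th root of unity, the $p$-th power of a difference operator of quantum $K$-theory is conjugate to the Adams operation $\Psi^p$ applied to a quantum multiplication. Integrality makes a product of $k$ such operators almost divisible by $p^k$ on the factor cut out by $e$. On the other hand, $\Psi^p$ acts on $H^{2j}(X)$ by $p^j$. So a product of $n-1$ classes on this factor must begin with a curve class, which gives the limit (Sections~\ref{sec:adams} and \ref{sec:blowup}).

On a resolution of a minimal model, the same estimate bounds the descendant invariants of that curve class. In the lci case we show that a curve class with this bound is orthogonal to the exceptional divisors. For this we build a flat section modulo $p$ from curves of degree $p$ in an ambient projective space. The exceptional divisors then drop out of \eqref{eq:main}, and a wall-crossing argument leaves $K_V^n$ (Section~\ref{sec:volume}).

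\section{Adams operations on quantum cohomology}\label{sec:adams}

\subsection{The main factor}
Put $H=H^{\mathrm{even}}(X;\Q)$, $r=\dim H$, $K=c_1(K_X)$ and $H_2=H_2(X;\Z)/\text{torsion}$. We write $|a|=j$ for $a\in H^{2j}$, and $(\ ,\ )$ for the Poincar\'e pairing. Let $\rk:H\to H^0=\Q$ be the projection and $H_+$ its kernel. Let $\varpi$ be the operator of cup product with $\pt$.

Let $\Gamma\subset H_2$ be the monoid generated by the classes with a nonzero genus-zero GW invariant. The interior $\cK\subset H^2(X;\R)$ of its dual cone is convex and contains all K\"ahler classes. Choose a homogeneous basis $\phi_1,\phi_2,\dots$ of the part $H^{\ge4}$ of $H$, and put
\[
\tau=\sum_a\tau_a\phi_a,\qquad \kappa=K+\sum_a(|\phi_a|-1)\tau_a\phi_a .
\]
By the dimension axiom, the big quantum product $*$ at $\tau$ is defined over $\Lambda=\Q[\tau][[Q^\Gamma]]$. Define
\[
Ma=e^{\tau/z}a+\sum_{\beta\ne0,\,k\ge0}\frac{Q^\beta}{k!}\ev_{1*}\Bigl(\frac{\ev_2^*a\,\prod_{i>2}\ev_i^*\tau}{z-\psi_1}\cap[\overline{\mathcal M}_{0,k+2}(X,\beta)]^{\vir}\Bigr).
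\]
For $L\in H^2$ let $\partial_LQ^\beta=(L\cdot\beta)Q^\beta$, and let $\partial_a=\partial/\partial\tau_a$. Then
\begin{equation}\label{eq:ode}
(z\partial_L+L)\circ M=M\circ(z\partial_L+L*),\qquad z\partial_a\circ M=M\circ(z\partial_a+\phi_a*).
\end{equation}
By the divisor equation, adding a class $\tau'\in H^2$ to the parameter replaces $Q^\beta$ by $Q^\beta e^{\tau'\cdot\beta}$ and multiplies $M$ by $e^{\tau'/z}$.

No rational curve passes through a general point of $X$. Hence $\pt*=\varpi$, the map $\rk$ is a homomorphism for $*$, and $M\varpi=\varpi M=\varpi$.

Each $\omega\in\cK$ defines a valuation $v$ on $\Lambda$, trivial on $\Q[\tau]$, with $v(Q^\beta)=\omega\cdot\beta$. We call $\omega$ \emph{generic} if it is injective on $H_2$, and we call $s>0$ \emph{generic} if $s\notin\omega(H_2\otimes\Q)$. Both are generic unless stated otherwise. For a ring $B$, let $B((Q))$ consist of the series $\sum b_\beta Q^\beta$ with finitely many terms below each valuation. The \emph{residue} of a series with $v\ge0$ is $b_0$. Put $\FF=\Q(\tau)((Q))$, let $\cO$ be its valuation ring, and put $\fa=H_+\otimes\cO$. This is a topologically nilpotent ideal of $(H\otimes\cO,*)$.

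The characters $\chi$ of the algebra $H\otimes\FF$ take values in Hahn series with coefficients in $\overline{\Q(\tau)}$ and exponents in $H_2\otimes\Q$. The \emph{level} of $\chi$ is $\min v(\chi(\fa))\in(0,\infty]$.

\begin{lem}\label{lem:char}
If $\chi\ne\rk$, then $u=-\chi(\kappa)$ is nonzero. If $\beta$ is the leading exponent of $u$, then $\chi$ has level $\omega\cdot\beta$, and
\[
\chi(L+\lambda\kappa)=(L\cdot\beta-\lambda)u+\text{terms of higher valuation}
\]
for $L\in H^2$ and $\lambda\in\Q$. We call $\beta$ the exponent of $\chi$.
\end{lem}

\begin{proof}
Let $\mu$ act on $H^{2j}$ by $j$. Homogeneity gives $-\partial_a(\kappa*)=\phi_a*+[\phi_a*,\mu]$, and the same identity holds for $\partial_L$ and $L$. Taking traces on the local factor of $\chi$ gives $\chi(\phi_a)=\partial_au$ and $\chi(L)=\partial_Lu$. These derivations do not decrease $v$, and $\kappa\in\fa$. All the claims follow.
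\end{proof}

Let $e_s\in H\otimes\FF$ be the sum of the units of the local factors of level greater than $s$. For large $s$ it is the unit $e$ of the local factor of $\rk$, which we call the \emph{main factor}. This factor is the generalized kernel of $\kappa*$. So
\begin{equation}\label{eq:f}
f_X=\int_Xe*\kappa^{*n}
\end{equation}
lies in $\operatorname{Frac}\Lambda$ and does not depend on $\omega$. It is invariant under the scaling $Q^\beta\mapsto b^{K\cdot\beta}Q^\beta$, $\tau_a\mapsto b^{|\phi_a|-1}\tau_a$.

\subsection{Difference operators}
Identify $K^0(X)\otimes\Q$ with $H$ by the Chern character. Take a variable $t_a$ for each $\phi_a$, and one more variable $t_0$. The Adams operation $\Psi^m$ acts on $H^{2j}$ by $m^j$, and raises $t_0$, $t_a$, $Q^\beta$ and $q=e^{-z}$ to the $m$-th power. On operators on $H$ it acts by conjugation. For $\bt\in H_+[[t]]$ without constant term, put
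\[
S(q)a=a+\sum_{\beta,k}Q^\beta\ev_{1*}\Bigl(\cO^{\vir}\otimes\frac{\ev_2^*a\otimes\bigotimes_{i>2}\ev_i^*\bt}{1-q\mathbb L_1}\Bigr)^{S_k},
\]
where $\mathbb L_1$ is the first cotangent line on $\overline{\mathcal M}_{0,k+2}(X,\beta)$. The coefficients of $S-1$ are rational in $q$, have poles only at roots of unity, and vanish at $\infty$. As before, $S\varpi=\varpi S=\varpi$.

\begin{thm}[Givental]\label{thm:adelic}
There are a class $\tau^\circ\in H^{\ge4}$, a parameter $\hat\tau\equiv\tau^\circ\bmod(t,Q)$, and cup product operators $\Delta$, $\Delta_\zeta$ independent of $t$ and $Q$, with the following property. Let $\hat M$ be $M$ at $\hat\tau$. For every primitive $m$-th root of unity $\zeta\neq1$, the Laurent expansions at $z=0$ satisfy
\begin{equation}\label{eq:adelic}
S(q)=\Delta\hat MR_1,\qquad S(\zeta q^{1/m})=\Delta_\zeta\Psi^m(\Delta\hat M)R_\zeta,
\end{equation}
where $R_1^{\pm1}$ and $R_\zeta^{\pm1}$ are power series in $z$, $t$ and $Q$.
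\end{thm}

This is \cite[Theorem 1]{Giv20}, differentiated with respect to the first input and evaluated where all inputs equal $\bt$. We have used that the cone of fake quantum $K$-theory is $\Delta$ times the cohomological cone, whose tangent spaces are the images of the operators $M$; see \cite{Coa03, GT14}. The value of $\tau^\circ$, which comes from the Todd class, will play no role.

Since $\rk\circ S=\rk$, we have $\rk\hat\tau=0$. Hence $R_1$ and $R_\zeta$ commute with $\varpi$. Moreover, $S$ and $\hat\tau$ involve only classes in $\Gamma$. Indeed, at a monomial of smallest degree with $\beta\notin\Gamma$, equation \eqref{eq:adelic} shows that the coefficient of $S$ is that of $\hat\tau$ divided by $1-q$. By the string equation $(1-q)(S1-1)$ tends to $\bt$ as $q\to\infty$, so this coefficient is zero.

At $Q=0$ we have $\hat\tau=\tau^\circ+\sum_{k\ge1}\Psi^k\bt/k^2$ by \cite[Section 2]{Giv20}. Given $(L_0,\lambda)\in H^2(X;\Z)\oplus\Z$, we choose $\bt$ by M\"obius inversion so that
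\begin{equation}\label{eq:slice}
\hat\tau|_{Q=0}=\log(1-t_0)\,(L_0+\lambda K)+\sum_a(1-t_0)^{\lambda(|\phi_a|-1)}(\tau^\circ_a+t_a)\phi_a .
\end{equation}
Then $\bt$ has coefficients in $\Z[1/N]$ for some $N$. Indeed, its $H^2$-part is $-t_0(L_0+\lambda K)$, and $\Psi^k/k^2$ is integral on $H^{\ge4}$. We take $(L_0,\lambda)=0$ unless stated otherwise.

Let $\fk$ be the field of iterated Laurent series in $t_0,t_1,\dots$ over $\Q$, and let $\fk_N$ be the subring with coefficients in $\Z[1/N]$. Substituting $\hat\tau$ embeds $\FF$ in $\fk((Q))$ and preserves $v$. We regard this embedding as an inclusion. A nonzero element of $\fk_N((Q))$ becomes a unit when $N$ is enlarged, and we enlarge $N$ freely. From now on $p$ is a sufficiently large prime, $\zeta$ is a primitive $p$-th root of unity, and $O(1)$ denotes a quantity bounded independently of $p$.

A \emph{direction} $\xi$ is either $\partial_L$ with $L$ integral, or $t_a\partial/\partial t_a$ with $a\ge0$. Put $c_\xi=L$ in the first case and $c_\xi=0$ in the second. Define
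\[
\hat\xi=c_\xi+\xi\hat\tau,\qquad x_\xi=\exp_*(-\hat\xi)-1,\qquad
\sigma_\xi=S^{-1}\circ e^{-c_\xi}q^{\xi}\circ S=A_\xi(q)\,q^\xi .
\]
By \eqref{eq:slice}, the direction $\xi_0=t_0\partial/\partial t_0$ satisfies
\begin{equation}\label{eq:xi0}
\hat\xi_0\equiv-\frac{t_0}{1-t_0}(L_0+\lambda\kappa)\pmod Q.
\end{equation}
For $\gamma\in H\otimes\fk((Q))$ put
\[
\Theta(\gamma)=\bigl(R_\zeta^{-1}\,\Psi^p(\gamma*)\,R_\zeta\bigr)\big|_{z=0}.
\]
This is a $\Psi^p$-linear ring homomorphism, and $\Theta(\pt)=p^n\varpi$.

\begin{lem}\label{lem:shift}
The entries of $A_\xi$ lie in $\Z[1/N][q^{\pm1}][[t]][[Q^\Gamma]]$. We have $A_\xi(1)=R_1^{-1}(1+x_\xi*)R_1|_{z=0}$. At $q=\zeta$ we have $\sigma_\xi^p=1+\Theta(x_\xi)$.
\end{lem}

\begin{proof}
Put $\nabla=z\xi+\hat\xi*$. By \eqref{eq:ode} and \eqref{eq:adelic}, $\sigma_\xi=R_1^{-1}e^{-\nabla}R_1$ near $q=1$. This gives $A_\xi(1)$.

Let $\zeta'$ be a primitive $m$-th root of unity. The operator $(\zeta')^\xi$ fixes the image of $\Psi^m$, and
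\[
e^{-c_\xi}q^{\xi/m}\circ\Psi^m=\Psi^m\circ e^{-c_\xi/m}q^{\xi/m}.
\]
Since $e^{-\nabla/m}$ is regular at $z=0$, equation \eqref{eq:adelic} shows that $A_\xi$ is regular at $\zeta'$. So its coefficients are Laurent polynomials. In the same way, the identity $e^{-pc_\xi}q^\xi\circ\Psi^p=\Psi^p\circ e^{-c_\xi}q^\xi$ gives the formula for $\sigma_\xi^p$.

The Taylor coefficients of $S$ at $q=0$ are integral $K$-classes when $\bt$ is integral. They are thus integer-valued polynomials in the coefficients of $\bt$, and lie in $\Z[1/N]$ for our input. The same then holds for $S^{-1}$ and $A_\xi$.
\end{proof}

\subsection{Two estimates}
Put $\eta=\zeta-1$. On $\Z_p[\zeta]((t))((Q))$ define the valuation
\[
v_s\Bigl(\sum b_\beta Q^\beta\Bigr)=\min_\beta\,(\omega\cdot\beta+s\ord_\eta b_\beta).
\]
Thus $v_s(p)=(p-1)s$. The valuation of a matrix is the minimum over its entries. Let $e_s^\xi$ be the idempotent of the eigenvalues of $x_\xi*$ with valuation greater than $s$.

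\begin{lem}\label{lem:lower}
For $k\ge0$ and directions $\xi,\xi_1,\dots,\xi_k$ we have
\[
v_s\bigl(\Theta(e_s^\xi*x_\xi^{*k})\bigr)\ge pks-O(1),\qquad
v_s\bigl(\Theta(e_s*x_{\xi_1}*\dots*x_{\xi_k})\bigr)\ge pks-O(1).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:shift}, the characteristic polynomial of $x_\xi*$ has coefficients in $\fk_N((Q))$. Factor it as $F_0F_1$, where the roots of $F_0$ have valuation greater than $s$ and those of $F_1$ less than $s$. Hensel's lemma only divides by the coefficient at the corresponding vertex of the Newton polygon. So $F_0$, $F_1$ and the polynomial expressing $e_s^\xi$ in $x_\xi$ have coefficients in $\fk_N((Q))$.

For fixed $b\in\fk_N((Q))$ and large $p$ we have $v_s(\Psi^pb)=pv(b)$. Hence $\Theta(e_s^\xi)$ is the projector onto the eigenvalues of $\sigma_\xi^p-1$ of valuation greater than $ps$. The first estimate is now Lemma~\ref{lem:DR}, applied over the completed fraction field.

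Let $\xi$ run over a basis of $H^2$ and over all $t$-directions. The residues of the classes $\hat\xi$ then span $H_+\otimes\fk$, so $e_s=\prod e_s^\xi$. Also $e_s*e_s^\xi=e_s$ for every $\xi$. The second estimate follows.
\end{proof}

\begin{lem}\label{lem:leading}
Suppose that, modulo multiples of $\pt$, the class $\gamma\in H\otimes\fk((Q))$ has leading term $Q^{\beta_0}\gamma_0$. There is $\delta>0$, independent of $p$, such that
\[
Q^{-p\beta_0}\Theta(\gamma)\equiv\bigl(S^{-1}\circ(\Psi^p\gamma_0\,\cup)\circ S\bigr)\big|_{q=\zeta}
\]
modulo multiples of $\varpi$ and terms $Q^\beta$ with $\omega\cdot\beta\ge p\delta$. The $Q^0$-coefficient of the right side is $\Psi^p\gamma_0\,\cup$.
\end{lem}

\begin{proof}
Up to these errors, $Q^{-p\beta_0}\Psi^p(\gamma*)$ is cup product with $\Psi^p\gamma_0$. Below valuation $p\delta$, the operator $\Delta_\zeta\Psi^p(\Delta\hat M)$ is also a cup product, so the two commute. Now use \eqref{eq:adelic}. Finally, $S|_{Q=0}$ is a cup product.
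\end{proof}

\section{Proof of the blow-up formula}\label{sec:blowup}

\subsection{Existence of the limit}

\begin{prop}\label{prop:weight}
Let $k\ge0$ and $a_1,\dots,a_k\in\fa$. Modulo multiples of $\pt$, the class $e_s*a_1*\dots*a_k$ has valuation at least $(k-n+1)s$. If $k=n-1$, its residue modulo $\pt$ lies in $H^{2n-2}\otimes\Q(\tau)$.
\end{prop}

\begin{proof}
Extend scalars to $\fk((Q))$. By Nakayama's lemma, $\fa$ is spanned over the valuation ring by monomials of positive degree in the $x_\xi$. So it suffices to treat $\gamma=e_s*x_{\xi_1}*\dots*x_{\xi_k}$ for all $k$.

Let $Q^{\beta_0}\gamma_0$ be its leading term modulo $\pt$, and suppose that $\gamma_0$ has a nonzero component in $H^{2j}$ with $j\le n-1$. For large $p$, this component of $\Psi^p\gamma_0$ has $\ord_\eta$ equal to $(p-1)j$. Lemmas~\ref{lem:lower} and \ref{lem:leading} give
\[
p\,\omega\cdot\beta_0+(p-1)js\ge pks-O(1).
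\]
Letting $p\to\infty$ gives $\omega\cdot\beta_0\ge(k-j)s$, which proves both claims.
\end{proof}

Letting $s\to\infty$, we obtain
\begin{equation}\label{eq:nilp}
e*\fa^{*n}\subset\FF\cdot\pt,\qquad e*\fa^{*(n+1)}=0.
\end{equation}
Since $(\pt,H_+)=0$, the case $k=n-1$ justifies the next definition.

\begin{defn}
For $a_i\in H_+\otimes\Q(\tau)$, let $I_s(a_1,\dots,a_n)\in\Q(\tau)$ be the residue of $\int_Xe_s*a_1*\dots*a_n$. Put $I_s(a)=I_s(a,\dots,a)$, and write $I_\infty$ for the form defined by $e$.
\end{defn}

By Proposition~\ref{prop:weight}, the symmetric form $I_s$ depends only on the $H^2$-components of its arguments. In particular, the residue of $f_X$ is $I_\infty(K)$.

\subsection{Independence of the parameters}

\begin{prop}\label{prop:const}
For $L\in H^2(X;\Q)$, the function $I_\infty(L)\in\Q(\tau)$ is a constant.
\end{prop}

\begin{proof}
Since $I_\infty$ is a polynomial, we may assume that $L$ is integral and nonzero on the exponents of all characters. Take $\xi=\partial_L$ and $s$ larger than all finite levels, so that $e_s^\xi=e$. Put
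\[
\theta=\frac{\sigma_\xi-1}{q-1},\qquad Y=\eta^{-p}(\sigma_\xi^p-1)\big|_{q=\zeta},\qquad\Pi=\Theta(e).
\]
By \eqref{eq:nilp}, $e*x_\xi^{*n}=b\cdot\pt$, where $b$ has residue $(-1)^nI_\infty(L)$. Lemma~\ref{lem:shift} shows that $b\in\fk_N((Q))$. Since $p/\eta^{p-1}\equiv-1\bmod\eta$, we get
\begin{equation}\label{eq:Yn}
Y^n\Pi1=\eta^{-n}\bigl(I_\infty(L)^p+\text{terms with }v_s>0\bigr)\pt .
\end{equation}
We compute the same coefficient by a formula that does not involve $p$.

Let $\mathfrak E$ be the ring of series $\sum b_{i,\beta}(q-1)^iQ^\beta$ with $b_{i,\beta}\in\fk_N$ and $is+\omega\cdot\beta\to\infty$. Distinct monomials have distinct valuations $is+\omega\cdot\beta$, so a nonzero element is a unit after enlarging $N$. Choose a relation $P(\theta)1\in\mathfrak E\cdot\pt$ of minimal degree. Normalize it and factor it as $P=P_1'P_0'$ as in Lemma~\ref{lem:hensel}.

For large $p$ the relation stays minimal at $q=\zeta$, because a nonzero minor stays nonzero. The operator $P_1'(\theta)$ is invertible on $\mathfrak E\cdot\pt$, and it is injective on the image of $\Pi$, where $\theta$ preserves a lattice. Hence
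\[
P_0'(\theta)\Pi1=a\cdot\pt
\]
for some $a\in\mathfrak E$ independent of $p$. The vectors $\theta^i\Pi1$ for $i<\deg P_0'$, together with $\pt$, are linearly independent. Indeed, modulo $\pt$ the module generated by $1$ has a quotient defined by $P_0'$. On this quotient $\theta$ preserves a lattice, so $\Pi=1$ there.

Multiply $\pt$ by a fixed monomial of sufficiently negative valuation. In the resulting basis, $\theta$ is given by an integral matrix over $\mathfrak E$ which does not depend on $p$. Take the $\fk_N$-span of the multiples of this basis by the monoid generated by $q-1$ and the monomials of that matrix. Truncate it at a fixed valuation, large enough to see the leading term of \eqref{eq:Yn}. We obtain a free $\fk_N$-module $W$ of finite rank with a linear operator $\theta$, both independent of $p$. The leading term of \eqref{eq:Yn} can be computed in $W/pW$.

Expand $Y=\eta^{-p}((1+\eta\theta)^p-1)$ by the binomial theorem. Using $\binom pi\equiv(-1)^{i-1}p/i\bmod p^2$ and $(1+\eta)^p=1$, we find that on $W/pW$
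\[
Y=\theta^p-\vartheta,\qquad\vartheta=\frac{\log(1+(q-1)\theta)}{\log q}.
\]
Here $\vartheta$ is a fixed operator on $W$, since $q-1$ is nilpotent there. For large $p$ the operator $\theta^p$ is semisimple, and it commutes with the nilpotent operator $Y$. So $-Y$ is the reduction of the nilpotent part of $\vartheta$.

It follows that $I_\infty(L)^p\equiv b'\bmod p$ for one $b'\in\fk_N$ and all large $p$. The derivatives of $b'$ vanish modulo all these primes, so $b'\in\Q$. Then $I_\infty(L)\equiv b'$ modulo all large $p$, and hence $I_\infty(L)=b'$.
\end{proof}

\begin{prop}\label{prop:chamber}
The number $I_\infty(K)$ is the same for all generic $\omega\in\cK$.
\end{prop}

\begin{proof}
Along a general segment in $\cK$, the leading exponents of a numerator and a denominator of $f_X$ change finitely many times. Consider one such point $\omega_0$. We may assume that its kernel on $H_2$ is $\Z\beta_0$. Put $y=Q^{\beta_0}$. By continuity, the functions $\int e*a_1*\dots*a_n$ with $a_i\in H_+$ have nonnegative valuation at $\omega_0$. Let $f_0\in\Q(y,\tau)$ be the residue of $f_X$ there. Its values at $y=0$ and $y=\infty$ are the numbers $I_\infty(K)$ on the two sides. Suppose that $f_0$ depends on $y$.

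Take $(L_0,\lambda)=(0,1)$, $\xi=\xi_0$ and $x=x_\xi$. By \eqref{eq:xi0} and Lemma~\ref{lem:char}, the generalized kernel of $x*$ is the main factor. Write the characteristic polynomial of $x*$ as $u^jF(u)$ with $h=F(0)\ne0$. By \eqref{eq:nilp},
\begin{equation}\label{eq:gh}
F(x)*x^{*n}=g\cdot\pt.
\end{equation}
Lemma~\ref{lem:shift} shows that $g$ and the coefficients of $F$ lie in $\Z[1/N][[t]][[Q^\Gamma]]$. By \eqref{eq:xi0} and the scaling invariance of $f_X$, the residue of $g/h$ at $\omega_0$ is
\[
\Bigl(\frac{t_0}{1-t_0}\Bigr)^nf_0(y,\tau^\circ+t).
\]

Some polar divisor of $f_0$ in $\PP^1\times\operatorname{Spec}\Q[\tau]$ dominates the second factor, so it meets the fiber over $\tau^\circ$. Hence $f_0(y,\tau^\circ+t)$ has a pole along an arc $(y(w),t_1(w),t_2(w),\dots)$ with $t_a(0)=0$. After perturbing the arc to high order, its entries are Laurent polynomials over a number field and the initial forms of $g$ and $h$ do not vanish on it. Choose $m:H_2\to\Z$ with $m(\beta_0)=1$. For a small $\epsilon>0$, substitute
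\[
Q^\beta\mapsto T^{\omega_0\cdot\beta}y(T^\epsilon)^{m(\beta)},\qquad t_a\mapsto t_a(T^\epsilon)\quad(a\ge1),
\]
and keep $t_0$ as a variable. The $T$-adic valuations of the images satisfy $v(g)<v(h)$.

Choose $s>v(h)$. Define $v_s$ as before, using a place above $p$ and giving $T$ valuation one. Since $\Psi^pb\equiv b^p\bmod p$ before the substitution, we have $v_s(\Psi^pg)=pv(g)$ and $v_s(\Psi^ph)=pv(h)$ for large $p$. In particular, the roots of $\Psi^pF$ have valuation less than $ps$. The operator $\sigma_\xi$ only shifts $t_0$, so it survives the substitution, and Lemma~\ref{lem:DR} applies to it. Applying $\Theta$ to \eqref{eq:gh} then gives
\[
pv(g)+n(p-1)s\ge pv(h)+pns-rs .
\]
This is false for large $p$.
\end{proof}

\begin{defn}
The quantum volume of $X$ is $\qvol(X)=I_\infty(K)\in\Q$.
\end{defn}

Two projective manifolds are \emph{symplectically deformation equivalent} if, after a diffeomorphism, K\"ahler forms on them are joined by a path of symplectic forms.

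\begin{thm}\label{thm:sympl}
The quantum volume is a symplectic deformation invariant of non-uniruled smooth projective varieties.
\end{thm}

\begin{proof}
The diffeomorphism preserves $K$ and the GW invariants \cite{LT99}. So it identifies the cones $\cK$ and the functions $f_X$.
\end{proof}

\subsection{Blow-ups}
Let $\pi:\wtil X\to X$ be the blow-up along a smooth connected center $Z$ of codimension $\rho\ge2$, with exceptional divisor $E$. Write the Novikov monomials of $\wtil X$ as $Q^{\pi_*\beta}\fq^{-E\cdot\beta}$. We use \cite[Theorems 1.1 and 5.18]{Iri23} in the following form. Over the graded ring $\C[z]((\fq^{-1/(2\rho-2)}))[[Q,\tilde\tau]]$ there are an invertible change of variables $\tilde\tau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{\rho-2})$ and an isomorphism of quantum $D$-modules
\[
\Phi:\operatorname{QDM}(\wtil X)\longrightarrow\tau^*\operatorname{QDM}(X)\oplus\bigoplus_j\varsigma_j^*\operatorname{QDM}(Z)
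\]
which preserves the pairings. At $Q=\tilde\tau=0$, we have $\tau\in\fq^{-1}H^{\ge4}[\fq^{-1}]$ and $\rk\varsigma_j\ne0$, and the first component of $\Phi(\pi^*a)$ is $a$ plus terms of negative order in $\fq$.

\begin{thm}\label{thm:blowup}
We have $\qvol(\wtil X)=\qvol(X)$. Hence $\qvol$ is a birational invariant of non-uniruled smooth projective varieties.
\end{thm}

\begin{proof}
Restrict $\tilde\tau$ to even classes with $\rk\tilde\tau=0$. The point class of $\wtil X$ is flat in $Q$, $\fq$ and $\tilde\tau$, and is an eigenvector of $\nabla_{z\partial_z}$. Euler multiplication is invertible on the summands of $Z$, so $\Phi(\pt)$ lies in the first summand. By flatness, $M\Phi(\pt)$ is independent of $Q$, $\fq$ and $\tilde\tau$. The initial conditions show that it equals $\pt$. Thus $\Phi(\pt)=e^{-\rk\tau/z}\pt$. Since $\Phi$ has no pole in $z$, we get $\rk\tau=0$ and $\Phi(\pt)=\pt$.

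At $Q=0$ the map $\tilde\tau\mapsto\tau$ is a formal submersion onto $H_+$. So this substitution preserves the valuation $v$ on $\Lambda$ defined by $\omega$, and in particular it is injective. At $z=0$, the map $\Phi$ intertwines Euler multiplications, so it identifies the main factors. By \eqref{eq:nilp}, multiplication by $e*\kappa^{*n}$ is the operator $f_X\cdot(\pt,-)\pt$, and similarly on $\wtil X$. Therefore $f_{\wtil X}(\tilde\tau)=f_X(\tau(\tilde\tau))$.

Take $\omega$ generic and close to a K\"ahler class. Then $f_{\wtil X}-\qvol(X)$ has positive valuation for $\pi^*\omega$, and hence for $\pi^*\omega-\epsilon E$ when $\epsilon>0$ is small. This proves the formula. Birational invariance follows from weak factorization \cite{AKMW02}.
\end{proof}

\section{Comparison with the canonical volume}\label{sec:volume}

\subsection{Wall-crossing}
Characters of the same level have the same exponent, because $\omega$ is generic.

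\begin{lem}\label{lem:wall}
Let $\beta$ be the exponent of a character, and let $J$ be the jump of the form $I_s$ as $s$ crosses $\omega\cdot\beta$. Then $J(L+(L\cdot\beta)K)=0$ for all $L\in H^2$.
\end{lem}

\begin{proof}
By homogeneity and Zariski density, we may assume that $L_0=L$ and $\lambda=L\cdot\beta$ are integral, and that $L\cdot\beta'\ne\lambda$ for all other exponents $\beta'$. Take $\xi=\xi_0$. By \eqref{eq:xi0} and Lemma~\ref{lem:char}, a character $\chi\neq\rk$ has $v(\chi(x_\xi))$ greater than its level exactly when its exponent is $\beta$. So for $s$ slightly larger than $\omega\cdot\beta$, the idempotent $e'=(1-e_s)*e_s^\xi$ is the sum of the units with exponent $\beta$. Fix two such values $s<s'$.

Put $\gamma=e'*x_\xi^{*n}$. By Proposition~\ref{prop:weight}, $\gamma=b\cdot\pt+\gamma'$ with $v(\gamma')=\delta>0$. Here $b\in\fk$ is $J(L+\lambda K)$ times a nonzero factor. Thus
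\[
\Theta(\gamma)=p^n\Psi^p(b)\varpi+\Theta(\gamma'),
\]
and $\Theta(\gamma')$ involves only monomials with $v\ge p\delta$. Lemma~\ref{lem:lower} at $s'$ gives $v_{s'}(\Theta(\gamma'))\ge pns'-O(1)$. A convex combination of these two bounds yields
\[
v_s(\Theta(\gamma'))\ge pns+p\delta(1-s/s')-O(1).
\]
Since $e_s*\gamma=0$ and $e_s*\pt=\pt$, we have $p^n\Psi^p(b)\varpi=-\Theta(e_s)\Theta(\gamma')$. Moreover $v_s(\Theta(e_s))\ge-O(1)$. If $b\neq0$, the left side has valuation $n(p-1)s$, which is a contradiction for large $p$.
\end{proof}

\subsection{Bounded curve classes}
Let $\pi:X\to V$ be a birational morphism to a projective variety, whose exceptional locus is a divisor $D=\bigcup D_i$. An effective class is \emph{contracted} if $\pi_*\beta=0$. Contracted classes form a face of the effective monoid, so we may set all other Novikov monomials to zero. We identify $H_2(X;\Q)$ with $H^{2n-2}$.

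\begin{defn}
A class $C\in H_2(X;\Q)$ is $s$-bounded if, for every $a\in H$, the quantity $\omega\cdot\beta+sj$ is bounded below over the monomials $Q^\beta z^j$ of $(C,Ma)$ with $\beta$ contracted.
\end{defn}

\begin{lem}\label{lem:decouple}
Suppose that every $s$-bounded class is orthogonal to all $D_i$. Then $I_s(D_i,-,\dots,-)=0$ for all $i$.
\end{lem}

\begin{proof}
Let $\gamma=e_s*x_{\xi_1}*\dots*x_{\xi_{n-1}}$, and let $\gamma_0=\sum_mt^mC_m\in H^{2n-2}\otimes\fk$ be its residue modulo $\pt$. As in Proposition~\ref{prop:weight}, it suffices to show that each $C_m$ is orthogonal to all $D_i$. If not, let $C=C_m$ be the first one that is not, in the ordering of monomials of $\fk$.

A class orthogonal to all $D_i$ restricts to zero on $D$, and its product with any class supported on $D$ is zero. Nonconstant contracted curves lie in $D$. So in contracted degrees, cup product with such a class commutes with $S$.

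Fix a contracted $\beta\ne0$ and an exponent $m'\ge0$. By Lemma~\ref{lem:leading} and the choice of $m$, for large $p$ the coefficient of $t^{pm+m'}Q^\beta$ in $\Theta(\gamma)$ is, modulo $\varpi$,
\[
p^{n-1}\,[t^{m'}Q^\beta]\bigl(S^{-1}\circ(C\,\cup)\circ S\bigr)\big|_{q=\zeta}.
\]
The entries of this coefficient of $S^{-1}(C\,\cup)S$ are fixed rational functions of $q$. For large $p$, the $\eta$-order of the value of such a function at $\zeta$ is its order $j$ at $q=1$. Lemma~\ref{lem:lower} gives $\omega\cdot\beta+sj\ge-O(1)$, with a constant independent of $\beta$ and $m'$.

Since $R_1^{\pm1}$ are power series which commute with $\varpi$, the same bound holds for $\hat M^{-1}(C\,\cup)\hat M$ modulo $\varpi$. This operator sends $a\in H_+$ to $(C,\hat Ma)\pt$. The substitution of $\hat\tau$ differs from $\tau=\tau^\circ+t$ by an invertible change of variables that is the identity modulo $Q$. So the bound holds for $(C,Ma)$. It also holds for $a=1$, because $z\partial_L(C,M1)+L\cdot C=(C,ML)$. Thus $C$ is $s$-bounded, a contradiction.
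\end{proof}

\subsection{Local complete intersections}\label{sec:lci}
Let $V\subset A=\PP^d$ be a terminal lci variety of codimension $c\ge2$. Choose a factorizing resolution \cite{BV03}. This is a sequence $\pi:\wtil A\to A$ of blow-ups with smooth centers over $\operatorname{Sing}V$, with the following properties. The strict transform $X$ of $V$ is smooth and has normal crossings with the exceptional divisors $G_j$, and
\[
\mathcal I_V\cdot\cO_{\wtil A}=\mathcal I_X\cdot\cO_{\wtil A}(-G),\qquad G=\sum g_jG_j .
\]
The exceptional divisors $D_i$ of $X\to V$ are the components of the $X\cap G_j$.

Blowing up $D_i$ in $\wtil A$ preserves these properties, does not change $X$, and adds $D_i$ to $G|_X$. By repeating this we arrange that $-G|_X$ is ample over $V$, and that every $D_i$ is the restriction of an exceptional divisor of $\wtil A$. Then $-G$ is nef over $A$, since it is relatively generated away from $X$. Locally over $A$, the equations of $V$ exhibit $X$ as the zero locus of a regular section of $\cO(-G)^{\oplus c}$.

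Write $K_\pi=K_{\wtil A/A}=\sum k_jG_j$ and $K'=K_\pi-cG$. By adjunction, $K'|_X=K_X-\pi^*K_V$. Inversion of adjunction for lci varieties \cite[Theorem 8.1]{EM09} says that $(A,cV)$ and $V$ have the same minimal log discrepancy along $\operatorname{Sing}V$. It exceeds one, so
\begin{equation}\label{eq:terminal}
k_j>cg_j\quad\text{for all }j.
\end{equation}

In this subsection, $\wtil M=\sum Q^\beta\wtil M_\beta$ and $*$ refer to $\wtil A$, at $\tau=0$ and in contracted degrees. Choose an exceptional divisor $\tilde\omega$, ample over $A$, with $\tilde\omega\ge\omega$ on the contracted curves of $X$. Put
\[
\ell(\beta)=(\tilde\omega+sK')\cdot\beta .
\]

\begin{lem}\label{lem:lefschetz}
If $C\in H_2(X;\Q)$ is $s$-bounded, then $\ell$ is bounded below on the classes $\beta$ for which $(C,\wtil M_\beta(-))\neq0$.
\end{lem}

\begin{proof}
Let $a\in H^{\mathrm{even}}(\wtil A)$ be homogeneous. The quantum Lefschetz theorem \cite[Theorem 2]{CG07}, differentiated in the direction $a$, gives
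\begin{equation}\label{eq:QL}
\sum_\beta Q^\beta\,\wtil M_\beta a\prod_{k=1}^{-G\cdot\beta}(kz-G)^c=M^{\mathrm{tw}}_{\tau'}(a').
\end{equation}
Here $M^{\mathrm{tw}}$ is twisted by the Euler class of $\cO(-G)^{\oplus c}$, a bundle which is convex on contracted curves. The class $a'$ is a power series in $Q$ with coefficients polynomial in $z$, and $\tau'\equiv0\bmod Q$. Since $\rk\circ\wtil M_\beta=0$ for $\beta\ne0$, we have $\rk\tau'=0$.

We claim that $(C,M^{\mathrm{tw}}_{\tau'}a')=(C,M(a'|_X))$, where $M$ is taken on $X$ at $\tau'|_X$. The contributions of constant maps agree. The other contributions come from Borel--Moore classes on $D$, obtained on the left by refined restriction to $X$. Only their top-dimensional parts pair with $C$, and these can be compared locally over $A$. There they agree by functoriality of virtual classes \cite{KKP03}.

Substituting $\tau'|_X$ preserves the boundedness of $(C,M(-))$. Indeed, its $H^2$-part contributes at most one extra factor $z^{-1}$. So $\tilde\omega\cdot\beta+sj$ is bounded below on the monomials of the pairing of $C$ with \eqref{eq:QL}. For $\beta\neq0$, the $Q^\beta$-coefficient of this pairing is
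\[
((-G\cdot\beta)!)^c\,z^{-cG\cdot\beta}\,(C,\wtil M_\beta a).
\]
By homogeneity it is a multiple of $z^{|a|-1+K'\cdot\beta}$. The lemma follows.
\end{proof}

Let $\mathsf h$ be the pullback of the hyperplane class to $\wtil A$. We identify the classes $w\in H_2(\wtil A;\Z)$ satisfying $\mathsf h\cdot w=0$ with the integer vectors $(G_j\cdot w)_j$. Call $w$ \emph{admissible} if $K_\pi\cdot w\ge0$ and
\begin{equation}\label{eq:adm}
w=\nu+\beta,\qquad G_j\cdot\nu\ge0\text{ for all }j,\qquad K_\pi\cdot\nu\le K_\pi\cdot w+d
\end{equation}
for some $\nu$ and some contracted $\beta$.

For such $w$ we have $G\cdot w\le G\cdot\nu$ and $\tilde\omega\cdot w\ge\tilde\omega\cdot\nu$. By \eqref{eq:terminal}, there are constants $\epsilon,b>0$ with
\[
K'\cdot w\ge\epsilon K_\pi\cdot w-b,\qquad\tilde\omega\cdot w\ge-b(K_\pi\cdot w+1).
\]
Put $s_0=(b+1)/\epsilon$. For $s\ge s_0$, a bound on $\ell(w)$ bounds $K_\pi\cdot w$, then $\nu$, and then $\beta$. Therefore
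\begin{equation}\label{eq:finite}
\text{only finitely many admissible $w$ have $\ell(w)$ below a given bound.}
\end{equation}

For an exceptional divisor $B$ on $\wtil A$, write $B*=\sum Q^\beta B_\beta$. For dimension reasons, the correspondence $B_\beta$ vanishes unless $|K_\pi\cdot\beta|\le d+1$. The next lemma constructs a flat section modulo $p$ and $\mathsf h$.

\begin{lem}\label{lem:flat}
Fix finite sets $W$, $W'$ of classes $w$, with $0\in W$. Assume that $W$ contains every admissible class $w-\beta$ with $w\in W'$, $\beta$ contracted and $|K_\pi\cdot\beta|\le d+1$. For large $p$ there are $a_w\in H^{\mathrm{even}}(\wtil A;\Z_{(p)})$, zero unless $w\in W$, such that $a_0=1$ and
\begin{equation}\label{eq:flat}
(B\cdot w)a_w+\sum_\beta B_\beta a_{w-\beta}\equiv0\pmod{(p,\mathsf h)}\qquad(w\in W').
\end{equation}
\end{lem}

\begin{proof}
Fix a point $o\in A\setminus V$. Let $U$ be the space of morphisms $\varphi:\PP^1\to A$ of degree $p$ with $\varphi(0)=o$. The torus $\C^*$ acts by rotating the source. Put $\wtil U=U\times_A\wtil A$, using evaluation at $\infty$. Writing $\varphi$ as a vector of polynomials with fixed constant term shows that $\wtil U$ is an open subset of a vector bundle over $\wtil A$.

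Consider one-pointed genus-zero stable maps to $\wtil A\times\PP^1$ of degree one over $\PP^1$, with the marking over $\infty$. Let $\cG_w$ be the space of those that have degree $G_j\cdot w$ on each $G_j$ and project to the graph of an element of $U$. It is proper over $\wtil U$, and its virtual dimension is $\dim U-K_\pi\cdot w$. Its virtual class pushes forward to a class
\[
\alpha_w\in A^{K_\pi\cdot w}_{\C^*}(\wtil U).
\]
A general $\varphi$ misses $\operatorname{Sing}V$, so $\alpha_0=1$. We will use only a finite set of classes $w$, independent of $p$.

\smallskip
\emph{Support and integrality.}
The arcs in $A$ whose lifts have contact orders $\nu_j$ with the $G_j$ form a cylinder of codimension $\sum\nu_j(k_j+1)$ \cite{ELM04}. For large $p$, jets of $\varphi$ of bounded total order at points other than $0$ can be prescribed independently. Each contact point moves in one parameter. Hence the maps whose strict transforms have a given total contact vector $\nu$ have codimension at least $K_\pi\cdot\nu$ in $U$.

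In the same way, the closed locus where the scheme $\varphi^{-1}(\operatorname{Sing}V)$ has length greater than $m$ has codimension at least $\epsilon'm$, for a constant $\epsilon'>0$ and $p\gg m$. Fix $m$ so large that removing this locus does not change the Chow groups of $\wtil U$ in the degrees that we use.

Over its complement, a curve in $\cG_w$ consists of a strict transform with bounded contact vector $\nu$, and of contracted trees of total class $w-\nu$. The stabilizers thus have bounded order, which is prime to $p$. So the virtual classes, their pushforwards and the splitting axiom are valid with coefficients in $\Z_{(p)}$ \cite{Vis89, Kre99}. The locus with contact vector $\nu$ has codimension at least $K_\pi\cdot\nu-d$ in $\wtil U$. Hence $\alpha_w=0$ unless $w$ is admissible.

\smallskip
\emph{The relation.}
Add a second marking with the insertion $B\times[\infty]$. In the equivariant Chow ring of $\PP^1$ we have $[\infty]=[0]-z$, for a suitable choice of sign of the parameter $z$. The insertion $B\times[0]$ gives zero, since the fiber over $0$ maps to $o$. So the result is $-z(B\cdot w)\alpha_w$. On the other hand, both markings now lie over the same point of $\PP^1$, hence on a common contracted tail. The splitting axiom gives
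\begin{equation}\label{eq:trr}
z(B\cdot w)\alpha_w+\sum_\beta B_\beta\alpha_{w-\beta}=0 .
\end{equation}
Here $B_\beta$ acts as a correspondence over $A$. The relation is first obtained on the open subset above, and then holds on all of $\wtil U$ by the choice of $m$.

\smallskip
\emph{Reduction modulo $p$.}
Restrict \eqref{eq:trr} to the maps $\varphi(t)=[\tilde o+t^p\mathbf v]$, where $\tilde o\in\C^{d+1}$ represents $o$. In $\wtil U$ they form the $\C^*$-bundle of $\cO(-1)$ over $\wtil A\setminus\{o\}$, and the torus acts on its fibers with weight $\pm p$. The equivariant Chow ring of this bundle is
\[
A^*(\wtil A)[z]/(\mathsf h^d,\ \mathsf h\pm pz).
\]
Reduce modulo $p$, put $z=1$, and lift the image of $\alpha_w$ to a class $a_w$ on $\wtil A$. This gives \eqref{eq:flat}.
\end{proof}

\begin{prop}\label{prop:lci}
Let $X\to V$ be the resolution above. There is $s_0$, depending only on the restriction of $\omega$ to contracted classes, such that for $s\ge s_0$ every $s$-bounded class $C$ is orthogonal to all $D_i$.
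\end{prop}

\begin{proof}
It suffices to show that $B\cdot C=0$ for every exceptional divisor $B$ on $\wtil A$. Subtract from $C$ a multiple of a line disjoint from $V$, so that $\mathsf h\cdot C=0$. This changes neither $B\cdot C$ nor the functionals $\psi_\beta=(C,\wtil M_\beta(-))|_{z=1}$ for $\beta\ne0$. Since $\wtil M$ commutes with $\mathsf h$, every $\psi_\beta$ now vanishes on the ideal $(\mathsf h)$. By Lemma~\ref{lem:lefschetz}, there is $b_0\geq0$ such that $\psi_\beta=0$ when $\ell(\beta)<-b_0$.

Let $W$ be the set of admissible classes with $\ell(w)\le b_0+s(d+1)$. It is finite by \eqref{eq:finite}. Let $W'$ be the finite set of $w$ such that $\ell(w)\le b_0$, the class $-w$ is contracted, and $w$ is an element of $W$ plus a contracted class. A contracted $\beta$ with $|K_\pi\cdot\beta|\le d+1$ has $\ell(\beta)\ge-s(d+1)$, so Lemma~\ref{lem:flat} applies.

Put $\mathbf a=\sum a_wQ^w$ and $\psi=\sum Q^\beta\psi_\beta$. Equation \eqref{eq:ode} on $\wtil A$ gives
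\[
\psi\bigl((\partial_B+B*)\mathbf a\bigr)=\partial_B\psi(\mathbf a)+(B\cdot C)\rk\mathbf a .
\]
The $Q^0$-coefficient of the right side is $B\cdot C$. That of the left side is the sum over $w\in W'$ of $\psi_{-w}$ applied to \eqref{eq:flat}. These finitely many functionals are $p$-integral for large $p$. So $B\cdot C\equiv0$ modulo all large primes.
\end{proof}

\subsection{The volume formula}

\begin{thm}\label{thm:volume}
If a smooth projective variety $X$ has a minimal model $V$ with lci singularities, then
\[
\qvol(X)=K_V^n=\vol(K_X).
\]
\end{thm}

\begin{proof}
Such an $X$ is not uniruled. By Theorem~\ref{thm:blowup}, we may assume that $\pi:X\to V$ is the resolution of Section~\ref{sec:lci}. Put $P=\pi^*K_V$, so that $K-P$ is a combination of the $D_i$. Let $\mathsf h$ be the pullback of the hyperplane class. We use
\[
\omega=\omega_1+b_1\mathsf h+b_2P,
\]
where $\omega_1$ is very general and close to a K\"ahler class, and $b_1,b_2$ are positive integers. The number $s_0$ of Proposition~\ref{prop:lci} depends only on $\omega_1$. Fix a very general $s\ge s_0$, then $b_1>ns$, and then $b_2\gg0$.

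First, $P^{*n}-P^n$ lies in $H_+\otimes\Lambda$ and involves only classes that are not contracted. So it has valuation at least $b_1$. By Proposition~\ref{prop:weight}, $e_s$ has valuation at least $(1-n)s$ modulo $\pt$. Since $\rk e_s=1$, we get
\begin{equation}\label{eq:start}
I_s(P)=P^n=K_V^n .
\end{equation}

Second, Lemma~\ref{lem:decouple} and Proposition~\ref{prop:lci} show that for every $s'\ge s$,
\begin{equation}\label{eq:inv}
I_{s'}\text{ is invariant under translation by multiples of }K-P .
\end{equation}

Third, the exponent $\beta$ of every character $\chi\neq\rk$ satisfies $P\cdot\beta\ge0$. To see this, consider the coefficients of the characteristic polynomial of $\kappa*$. Since $P$ is nef and integral, their leading exponents $\beta_i$ are independent of $b_2$ when $b_2$ is large. By the Newton polygon, $\beta$ is one of the finitely many classes $(\beta_i-\beta_j)/(j-i)$. Since $\omega\cdot\beta>0$ and $b_2$ is large, $P\cdot\beta\ge0$.

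Now let $J$ be the jump at a level $\omega\cdot\beta>s$. By Lemma~\ref{lem:wall}, it vanishes on the image of $L\mapsto L+(L\cdot\beta)K$. If $K\cdot\beta\ne-1$, this map is invertible, so $J=0$. If $K\cdot\beta=-1$, its image is the hyperplane $\beta^\perp$. In that case $(K-P)\cdot\beta<0$, so \eqref{eq:inv} again gives $J=0$. Thus $I_\infty=I_s$. By \eqref{eq:inv} and \eqref{eq:start},
\[
\qvol(X)=I_\infty(K)=I_s(K)=I_s(P)=K_V^n.\qedhere
\]
\end{proof}

Theorems~\ref{thm:sympl} and \ref{thm:volume} give the result announced in the introduction.

\begin{coro}\label{cor:main}
Among smooth projective varieties having a minimal model with lci singularities, the canonical volume and the property of being of general type are symplectic deformation invariants.
\end{coro}

\begin{exam}[The correction is needed]
Let $V\subset\PP^6$ be a hypersurface of degree $m\ge7$ whose only singularity is an ordinary double point. This is not a quotient singularity. Let $X$ be the blow-up of $V$ at this point. Then $K_X=\pi^*K_V+3E$ and $E^5=2$, so
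\[
K_X^5=m(m-7)^5+486,\qquad\qvol(X)=m(m-7)^5 .
\]
For $m=7$, the variety $X$ has Kodaira dimension zero although $K_X^5>0$.
\end{exam}

\begin{rmk}
The proof of Theorem~\ref{thm:volume} applies to any minimal model that has a resolution satisfying the conclusion of Proposition~\ref{prop:lci}. That conclusion concerns only GW invariants of curves in the fibers of the resolution. Proving it for all terminal singularities would establish \eqref{eq:main} for every variety with a minimal model.
\end{rmk}

\appendix
\section{Difference modules at a root of unity}

We prove the estimate used above. It is a $q$-analogue of standard facts on $p$-adic differential modules; compare \cite[Chapters 2 and 6]{Ked10}.

Let $\EE$ be a complete valued field, or the ring $\mathfrak E$ of Proposition~\ref{prop:const}. Let $\EE^\circ$ be its subring of integral elements, those with $v\geq0$. Let $\sigma_0$ be an isometric automorphism fixing a unit $\eta$ with $v(\eta)=s>0$, and assume that $v(\sigma_0a-a)\ge v(a)+s$ for all $a$. Twisted polynomials in $\theta$ are defined by the rule
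\[
\theta a=\sigma_0(a)\theta+(\sigma_0a-a)/\eta .
\]
Those with integral coefficients form a subring. Call a polynomial \emph{small} if all its coefficients have positive valuation.

\begin{lem}\label{lem:hensel}
Let $P$ have degree $j$, and suppose that it is the sum of a monic integral polynomial of degree $j_0$ and a small polynomial. Then $P=P_0P_1=P_1'P_0'$. Here $P_0,P_0'$ are monic and integral of degree $j_0$, and $P_1-1$, $P_1'-1$ are small of degree at most $j-j_0$.
\end{lem}

\begin{proof}
Start with the given monic polynomial as $P_0$, and with $P_1=1$. Euclidean division writes the error $P-P_0P_1$ as $P_0V+U$ with $\deg U<j_0$, where $U$ and $V$ have valuation at least that of the error. Replace $P_0,P_1$ by $P_0+U$, $P_1+V$. Each step increases the valuation of the error by at least its initial value, so the process converges. The other factorization is symmetric.
\end{proof}

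\begin{lem}\label{lem:DR}
Suppose that $\EE$ is a field, $\eta=\zeta-1$ and $\sigma_0^p=1$. Let $\sigma$ be a $\sigma_0$-linear operator on $\EE^r$ with an integral matrix. Let $\Pi$ be the spectral projector of $\sigma^p-1$ for the eigenvalues of valuation at least $ps$. Then for every $k\ge0$,
\[
v\bigl((\sigma^p-1)^k\Pi\bigr)\ge(pk-r)s .
\]
\end{lem}

\begin{proof}
Put $\theta=(\sigma-1)/\eta$. Then $Y=(\sigma^p-1)/\eta^p$ is a monic integral polynomial in $\theta$, and $\Pi$ commutes with $\theta$. The image of $\Pi$ contains a $Y$-stable lattice $\mathcal L$, and hence the $\theta$-stable lattice generated by the $\theta^i\mathcal L$ for $i<p$. Conversely, every finitely generated $\theta$-stable $\EE^\circ$-submodule lies in the image of $\Pi$.

Let $m\ne0$ be an integral vector. Choose a relation $P(\theta)m=0$ of degree $j\le r$, and scale it so that Lemma~\ref{lem:hensel} applies. The module
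\[
\mathcal N=\sum_{i<j_0}\EE^\circ\,\theta^iP_1(\theta)m
\]
is $\theta$-stable, so $\Pi$ is the identity on it. It is contained in $\eta^{-r}(\EE^\circ)^r$. The operator $P_1'(\theta)$ is injective on the image of $\Pi$, since it is congruent to the identity on a lattice. Hence $\Pi P_0'(\theta)m=0$.

Consider the map $(U,V)\mapsto UP_1+VP_0'$ on integral polynomials with $\deg U<j_0$ and $\deg V<j-j_0$. Modulo the maximal ideal it is a bijection onto the polynomials of degree less than $j$. So $1=UP_1+VP_0'$ for some such $U,V$. Therefore $\Pi m=U(\theta)P_1(\theta)m\in\mathcal N$, and $Y^k\Pi m\in\mathcal N$ for all $k$.
\end{proof}

\end{document}
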